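# Products of area-minimizing surfaces need not be area-minimizing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two calibrated submanifolds of Euclidean spaces whose Cartesian product is not area-minimizing. One factor has dimension three, the least possible. We also construct a mass-minimizing cone $C$ with an isolated singularity such that $C\times C$ is not area-minimizing. We answer in the negative Federer's 1969 question of whether mass is multiplicative, and we determine the order of growth of the corresponding defect for comass. The main tool is the compound-matrix structure of Slater determinants.

## 1. Introduction

Call a current *mass-minimizing* if it has least mass $\mathbf M$ among all real normal currents with the same boundary. For a cone, this is required in every ball about the vertex. We consider two old questions.

1. Is the Cartesian product of two mass-minimizing currents in Euclidean spaces mass-minimizing?
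2. (Federer [F1, 1.8.4 and 4.1.8].) Does the mass norm satisfy $\|\xi\wedge\eta\|=\|\xi\|\,\|\eta\|$ for multivectors in orthogonal spaces? Is $\mathbf M(S\times T)=\mathbf M(S)\mathbf M(T)$ for currents?

**Previous results.** Federer proved multiplicativity when one factor is simple. Morgan [M, Theorems 5.1, 5.2] answered Question 1 positively, and proved that the dual norm, comass, is multiplicative, in these cases:

- one factor has dimension or codimension at most two;
- both have dimension three, or both have codimension three.

Zhang [Z2] proved that products of cones satisfying Lawlor's criterion [L] are minimizing. His 2026 paper [Z3, §4] records Question 1 as open in general.

Züst [Zü] showed that comass is not multiplicative. He found calibrations $\varphi,\psi$ of degree 8 on orthogonal spaces with $\|\varphi\wedge\psi\|\ge 294/256$. This decides neither question, because a product surface might be calibrated by a form other than $\varphi\wedge\psi$. We must exclude every form.

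**Theorem A.** *There is $q_0$ such that the following hold whenever $p,q\ge3$ and $\max(p,q)\ge q_0$.*

1. *There are a $p$-vector $\xi$ and a $q$-vector $\eta$ in orthogonal Euclidean spaces with $\|\xi\wedge\eta\|<\|\xi\|\,\|\eta\|$. There are normal currents of these dimensions with $\mathbf M(S\times T)<\mathbf M(S)\mathbf M(T)$.*
2. *There are compact oriented submanifolds $M^p,N^q$ of Euclidean spaces such that $M\times N$ has the same boundary as an integral current of smaller mass. Each of $M,N$ is a finite disjoint union of flat discs and is calibrated by a constant form.*

*If the discs may intersect, there is also an example as in (2) with $M$ of codimension three.*

Thus Morgan's hypotheses "dimension at most two" and "codimension at most two" are both sharp. The failure can also be local.

**Theorem B.** *There is a mass-minimizing cone $C$ of multiplicity one, whose link is a smooth compact embedded manifold, such that $C\times C$ does not minimize mass among integral currents in any neighbourhood of the origin.*

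Let $K(p,q)$ be the supremum of $\|\varphi\wedge\psi\|$ over forms of comass one and degrees $p,q$ on orthogonal spaces.

**Theorem C.** *There is an absolute $c>0$ such that for $2\le p\le q$,*
$$c\,p^{-3}\binom{p+q-4}{p-2}^{1/2}\le K(p,q)\le\binom{p+q-4}{p-2}^{1/2}.$$

In particular $K(3,q)\asymp\sqrt q$ and $K(p,p)=2^{p-O(\log p)}$.

We do not optimize $q_0$, and finitely many pairs $(p,q)$ remain undecided. The manifolds in Theorem A and the link in Theorem B are disconnected.

**Method.** A Slater determinant is a simple multivector. Dupuy and Friesecke [DF, §5.2] show that its matricization splits into blocks governed by the compound matrices of a single matrix. Its singular values are therefore, up to a common factor, the subset products of one list of numbers. We average this structure over the characters of a linear code to obtain an inequality that every calibration of a product must satisfy. We then construct calibrated planes that force a violation.

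Testing an object and its dual on a diagonal vector is a device used in [HW] and [Zü]. Spanning arguments were used to pass from one norm to its dual in [HMVG]. Lemma 5 follows the idea of Federer's stable norm [F2]. Lemma 8 uses Lawlor's vanishing calibrations [L], with extra factors supplying room as in [Z1].

## 2. Notation

We write $|\cdot|$ for Euclidean, Hermitian and Frobenius norms, and $\pi_U$ for orthogonal projection. A *plane* is a real unit simple multivector.

The comass $\|\varphi\|$ is the maximum of $|\varphi(v_1\wedge\dots\wedge v_p)|$ over real unit vectors, or equivalently over orthonormal ones. Extending $\varphi$ complex-multilinearly and allowing complex unit vectors defines $\|\varphi\|_{\mathbb C}$. The mass $\|\xi\|$ is the norm dual to comass. It equals the minimum of $\sum|\xi_j|$ over decompositions of $\xi$ into simple vectors. For a 1-form $\lambda$ we have $\|\lambda\wedge\varphi\|\le|\lambda|\,\|\varphi\|$.

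Let $\xi=v_1\wedge\dots\wedge v_p$ with unit vectors $v_j$, and put $\operatorname{wt}(U)=\sum_j|\pi_Uv_j|^2$. Hadamard's inequality and AM–GM give
$$|\xi_I|^2\le\prod_{j\in I}\operatorname{wt}(\mathbb Ce_j),\qquad |\pi_U\xi|\le\big(\operatorname{wt}(U)/p\big)^{p/2},\tag{1}$$
where the $\xi_I$ are the coordinates of $\xi$.

The Hodge star is the complex-linear map with $*e_I=\pm e_{I^c}$ and $e_I\wedge *e_I=e_1\wedge\dots\wedge e_n$. It preserves norms and simplicity. Define $*\varphi$ by $(*\varphi)(*\xi)=\varphi(\xi)$.

A finite family $\mathcal P$ of planes is *calibrated* if some form of comass at most one equals 1 on all of them. By Hahn–Banach, for any fixed weights $a_P>0$ this is equivalent to $\|\sum a_PP\|=\sum a_P$.

Call families $\mathcal P$ in $V$ and $\mathcal Q$ in $V'$ a **bad pair** if each is calibrated but $\{P\wedge Q\}$ is not calibrated in $V\oplus V'$. For a bad pair and any positive weights,
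$$\Big\|\sum a_PP\wedge\sum a_QQ\Big\|<\Big(\sum a_P\Big)\Big(\sum a_Q\Big)=\Big\|\sum a_PP\Big\|\,\Big\|\sum a_QQ\Big\|.\tag{2}$$

Three operations preserve bad pairs:

- enlarging $V$ or $V'$;
- *padding*, which wedges every plane of one family with a new orthogonal unit vector;
- applying the Hodge star to both families.

In each case a calibration of the new products would give one of the old products, by restriction, contraction or duality.

## 3. An inequality for all calibrations

Let $V=\mathbb R^n$. Let $\hat V=V\oplus JV$ be the real space underlying $\mathbb C^n$, with $J$ its complex structure. Given a plane $P=v_1\wedge\dots\wedge v_d$ in $V$ with a chosen orthonormal basis, its **twists** are the planes
$$J^{k_1}v_1\wedge\dots\wedge J^{k_d}v_d\quad\text{in }\hat V,\qquad k\in\mathbb Z_4^d,\quad \textstyle\sum k_j=0.$$
A real form $\varphi$ on $V$ extends complex-multilinearly to $\mathbb C^n$. Its real part is a form $\hat\varphi$ on $\hat V$. We have $\|\hat\varphi\|\le\|\varphi\|_{\mathbb C}$, and $\hat\varphi$ equals $\varphi(P)$ on every twist of $P$.

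For $v\in V$ put $v^\pm=\frac12(v\mp iJv)\in\hat V\otimes\mathbb C$, and extend these two maps to multivectors. Since $J^kv=i^kv^++i^{-k}v^-$, averaging over $k$ kills all mixed terms. So the average of the twists of $P$ is $RP$, where $R\xi=\xi^++\xi^-$ is *linear* in $\xi$.

Use a prime to denote the second summand of a direct sum. For $1\le p<n$ and a real $n$-form $\Phi$ on $\hat V\oplus\hat V$, set
$$B_\Phi(\xi,\zeta)=\Phi\big(R\xi\wedge(R{*\zeta})'\big),\qquad \xi,\zeta\in\Lambda_pV.$$
Extend $B_\Phi$ complex-bilinearly.

**Proposition 1.** *Let $\mathcal F$ be a subgroup of $\mathbb Z_m^p$. Let $(x_{r,a})$ and $(y_{r,a})$ be two orthonormal systems in $\mathbb C^n$, indexed by $1\le r\le p$ and $a\in\mathbb Z_m$. Put $x_S=x_{1,S_1}\wedge\dots\wedge x_{p,S_p}$, and define $y_S$ likewise. If $\|\Phi\|\le1$, then*
$$\Big|\sum_{S\in\mathcal F}B_\Phi(x_S,y_S)\Big|\le4(\mathrm em)^{p/2}.$$

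*Proof.* For signs $\sigma,\tau$, define a complex-linear map
$$\iota_{\sigma\tau}:\mathbb C^n\oplus\mathbb C^n\to(\hat V\oplus\hat V)\otimes\mathbb C,\qquad e_j\mapsto e_j^\sigma,\quad e_j'\mapsto(e_j^\tau)'.$$
The real and imaginary parts of $\iota_{\sigma\tau}v$ both have length $|v|/2$. Multilinear expansion therefore gives $\|\iota_{\sigma\tau}^*\Phi\|_{\mathbb C}\le1$. The form $\Psi=\sum_{\sigma,\tau}\iota_{\sigma\tau}^*\Phi$ thus satisfies
$$\|\Psi\|_{\mathbb C}\le4,\qquad B_\Phi(\xi,\zeta)=\Psi\big(\xi\wedge(*\zeta)'\big).$$

Let $A=\sum c_{r,a}x_{r,a}y_{r,a}^{\mathsf T}$. Expansion and Cauchy–Binet give
$$G(A):=\bigwedge_{j=1}^n(Ae_j+e_j')=\sum_I(\Lambda^{|I|}A)e_I\wedge(*e_I)'=\sum_Tc_T\,x_T\wedge(*y_T)'.\tag{3}$$
Here $T$ ranges over all sets of indices $(r,a)$, the wedges $x_T,y_T$ are taken in lexicographic order, and $c_T=\prod_{(r,a)\in T}c_{r,a}$. Up to phases, (3) is the singular value decomposition of the Slater determinant $G(A)$. In particular $|G(A)|^2=\prod(1+|c_{r,a}|^2)$.

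Take $c_{r,a}=m^{-1/2}z_r\chi_r(a)$, where $|z_r|=1$ and $\chi=(\chi_1,\dots,\chi_p)$ is a character of $\mathbb Z_m^p$ trivial on $\mathcal F$. Since $G(A)$ is simple,
$$|\Psi(G(A))|\le4(1+1/m)^{pm/2}\le4\mathrm e^{p/2}.$$
Multiply (3) by $\overline{z_1\cdots z_p}$ and average over $z$ and $\chi$. The first average keeps the sets $T$ with exactly one index for each $r$. The second keeps those belonging to $\mathcal F$. The result is $m^{-p/2}\sum_{S\in\mathcal F}x_S\wedge(*y_S)'$. Applying $\Psi$ proves the claim. ∎

## 4. A bad pair in degree three

We will glue $m^2$ copies of one calibration along subspaces where it is very small. The linear span of the calibrated planes will nevertheless contain multivectors supported in those shared subspaces. This forces the values of $B_\Phi$ there. In this section $C$ denotes absolute constants.

### 4.1. The building block

Let $U=\operatorname{Sym}^{2k}\mathbb R^2\subset(\mathbb R^2)^{\otimes k}\otimes(\mathbb R^2)^{\otimes k}$, viewed as a space of symmetric $2^k\times2^k$ matrices. The trilinear form $t(X,Y,Z)=\operatorname{tr}(XYZ)$ is symmetric on $U$. With the bilinear dot product on $\mathbb C^2$,
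$$t(x^{\otimes2k},y^{\otimes2k},z^{\otimes2k})=(x\cdot y)^k(y\cdot z)^k(z\cdot x)^k.$$
Let $\gamma$ be the restriction to $U\oplus U\oplus U$ of the 3-form $\sum_{a,b,c} dX_{ab}\wedge dY_{bc}\wedge dZ_{ca}$. It equals $t$ on one vector from each summand, taken in order. It vanishes if two arguments lie in the same summand.

Fix the unit vector $u=(2,i)/\sqrt5$, so that $u\cdot u=3/5$. Let $E\subset U$ be the two-dimensional space spanned by the real and imaginary parts of $u^{\otimes2k}$. Let $W$ be its orthogonal complement in $U$.

**Lemma 2.** *We have $\|\gamma\|_{\mathbb C}\le1$. There is an absolute $\rho<1$ such that for unit vectors $X\in E\otimes\mathbb C$ and $Y,Z\in U\otimes\mathbb C$,*
$$|t(X,Y,Z)|\le\delta:=2(2k+1)^2\rho^k.$$

*Proof.* Let $\xi$ be a wedge of three unit vectors. By (1), $|\gamma(\xi)|\le\operatorname{tr}(\tilde X\tilde Y\tilde Z)$, where the entries of these matrices are the square roots of the coordinate weights. Since $|\tilde X|^2+|\tilde Y|^2+|\tilde Z|^2=3$, the trace is at most $|\tilde X||\tilde Y||\tilde Z|\le1$.

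Let $\rho$ be the maximum of $|u\cdot y||y\cdot z||z\cdot u|$ over unit $y,z\in\mathbb C^2$. The value 1 would force $y$ and $z$ to be multiples of $\bar u$, but then $|y\cdot z|=3/5$. So $\rho<1$.

Write $X=\alpha u^{\otimes2k}+\beta\bar u^{\otimes2k}$. These two unit tensors have Hermitian product of modulus at most $1/2$, so $|\alpha|+|\beta|\le2$. By Schur's lemma,
$$Y=(2k+1)\int\langle Y,y^{\otimes2k}\rangle\,y^{\otimes2k}\,dy,$$
where $dy$ is the uniform probability measure on the unit sphere of $\mathbb C^2$. Expanding $Z$ in the same way gives the bound. ∎

### 4.2. Gluing

Let $\mathcal F=\{S\in\mathbb Z_m^3:S_1+S_2+S_3=0\}$, with $m\ge2$. Any two entries of $S\in\mathcal F$ determine $S$.

**Lemma 3.** *There are signs $\varepsilon_S$ such that for all unit $x,y,z\in\mathbb C^m$,*
$$\Big|\sum_{S\in\mathcal F}\varepsilon_Sx_{S_1}y_{S_2}z_{S_3}\Big|\le C\log^2m.$$

*Proof.* First take $x,y,z\in\{0,\pm1\}^m$, and let $s$ be their largest support size. There are at most $(3m)^{3s}$ such triples. The sum has at most $|x|^2|y|^2|z|^2/s$ nonzero terms. For random signs, Hoeffding's inequality shows that its modulus exceeds $\sqrt{10\log(3m)}\,|x||y||z|$ with probability at most $2(3m)^{-5s}$. Since $\sum_{s\ge1}2(3m)^{-2s}<1$, some choice of signs avoids all these events.

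A real unit vector can be written as $x=\int_0^\infty x^{(h)}dh$, where $x^{(h)}=\operatorname{sign}(x)1_{\{|x|>h\}}$ coordinatewise. If $x_j^*$ is the decreasing rearrangement of the $|x_j|$, then
$$\int_0^\infty|x^{(h)}|\,dh=\sum_jx_j^*\big(\sqrt j-\sqrt{j-1}\big)\le\sqrt{1+\log m}.$$
Apply this to the real and imaginary parts of all three vectors. ∎

Form the orthogonal sum $V=V_1\oplus V_2\oplus V_3$, where
$$V_r=\bigoplus_{a\in\mathbb Z_m}E_{r,a}\ \oplus\ \bigoplus_{S\in\mathcal F}W_{r,S}$$
and the summands are copies of $E$ and $W$. Put
$$W_S=\bigoplus_rW_{r,S},\qquad U_S=\bigoplus_r(E_{r,S_r}\oplus W_{r,S})\cong U\oplus U\oplus U.$$
Let $\gamma_S$ be the pullback of $\gamma$ under $\pi_{U_S}$, and set $\varphi=\sum_S\varepsilon_S\gamma_S$.

For $S\ne T$, the projection of $U_T$ to $U_S$ lies in a single $E_{r,a}$. Hence
$$\gamma_S\text{ vanishes whenever two arguments lie in }U_T,\quad T\neq S.\tag{4}$$

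**Lemma 4.** *If $m=2^{12k}$ and $k$ is large, then $\|\varphi\|_{\mathbb C}\le1$.*

*Proof.* Write $\varepsilon_S\gamma_S=\alpha_S+\beta_S$, where $\alpha_S=\varepsilon_S\pi_{W_S}^*\gamma_S$. We first bound $\beta=\sum_S\beta_S$.

Take complex unit vectors $x,y,z$ in $V_1,V_2,V_3$ respectively. Denote the components of $x$ by $x_a\in E_{1,a}$ and $x_S\in W_{1,S}$, and similarly for $y,z$. Then $\beta(x,y,z)$ is a sum of seven terms, each with at least one argument of type $E$. Up to permuting the arguments, Lemma 2 gives the following bounds.

- Type $EWW$ is at most $\delta\sum_S|x_{S_1}||y_S||z_S|\le\delta$.
- Type $EEW$ is at most $\delta\sum_S|x_{S_1}||y_{S_2}||z_S|\le\delta$, by Cauchy–Schwarz.
- Type $EEE$ is at most $C\delta\log^2m$, by expanding in an orthonormal basis of $E$ and using Lemma 3.

Passing to arbitrary unit arguments costs a factor of at most 6. Also $\|\beta_T\|_{\mathbb C}\le C\delta$ for each $T$. For large $k$ and every $T$, the form $\beta'=\beta-\beta_T$ therefore satisfies
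$$\|\beta'\|_{\mathbb C}\le Ck^4\rho^k\le1/12.$$

Now let $\xi=v_1\wedge v_2\wedge v_3$ with complex unit vectors $v_j$. Put $\mu_S=\operatorname{wt}(W_S)/3$, choose $T$ maximizing $\mu_T$, and put $\mu=\operatorname{wt}(U_T)/3$. Then $\sum_{S\ne T}\mu_S\le1-\mu$, and $\mu_S\le1/2$ for $S\ne T$. By (1),
$$|\gamma_T(\xi)|\le\mu^{3/2}\le\mu,\qquad\sum_{S\ne T}|\alpha_S(\xi)|\le\sum_{S\ne T}\mu_S^{3/2}\le\frac{1-\mu}{\sqrt2}.$$

Write $v_j=a_j+b_j$ with $a_j=\pi_{U_T}v_j$. By (4),
$$\beta'(\xi)=\beta'(a_1,b_2,b_3)+\beta'(b_1,a_2,b_3)+\beta'(b_1,b_2,v_3).$$
Its modulus is at most $\frac1{12}\sum|b_j|^2=\frac14(1-\mu)$. Altogether,
$$|\varphi(\xi)|\le\mu+(1-\mu)\big(2^{-1/2}+\tfrac14\big)\le1.\qquad∎$$

### 4.3. No form calibrates the products

For $v\in\mathbb C^2$, let $\xi_S(v)$ be the wedge of the three copies of $v^{\otimes2k}$ in $U_S\otimes\mathbb C$. By (4),
$$\varphi(\xi_S(v))=\varepsilon_S(v\cdot v)^{3k}.$$
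Let $\mathcal P_0$ consist of the planes $\varepsilon_S\xi_S(v_j)$, where $S\in\mathcal F$ and $v_j=(1,j)/\sqrt{1+j^2}$ for $0\le j\le6k$.

Let $\mathcal P$ consist of their twists, and $\mathcal Q$ of the twists of their Hodge duals. These families have dimensions $3$ and $q_0:=\dim V-3$. By Lemma 4 they are calibrated by $\hat\varphi$ and $\widehat{*\varphi}$.

Suppose $\Phi$ calibrates all the products. Averaging over twists gives $B_\Phi(P,\tilde P)=1$ for $P,\tilde P\in\mathcal P_0$. By bilinearity,
$$B_\Phi(\xi,\zeta)=\varphi(\xi)\varphi(\zeta)$$
on the complex span of $\mathcal P_0$.

The map $\xi_S$ is a homogeneous polynomial of degree $6k$ in two variables. By interpolation, $\xi_S(u)$ lies in that span. Moreover $\xi_S(u)=x_S$, where $x_{r,a}$ is the copy of $u^{\otimes2k}$ in $E_{r,a}\otimes\mathbb C$. These vectors are orthonormal, so Proposition 1 gives
$$m^2(3/5)^{6k}\le4(\mathrm em)^{3/2}.$$
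With $m=2^{12k}$ this says $(6/5)^{6k}\le4\mathrm e^{3/2}$, which is false for large $k$. **Thus $(\mathcal P,\mathcal Q)$ is a bad pair.**

We also need rationality. The spaces $U,E,W$ are spanned by tensors with rational entries. This gives $V$ and $\hat V$ rational structures with rational inner products. The planes of $\mathcal P_0$ and their orthogonal complements are rational subspaces. By Gram–Schmidt, we can choose the bases defining the twists to consist of multiples of rational vectors. Then all planes of $\mathcal P$ and $\mathcal Q$, and their Hodge duals in $\hat V$, are rational for one lattice in $\hat V$.

## 5. Proof of Theorem A

**Lemma 5.** *Let $(\mathcal P,\mathcal Q)$ be a bad pair whose planes are rational for lattices $\Gamma\subset V$ and $\Gamma'\subset V'$. There is an integer $b\geq1$ with the following property. Let $A$ be a cycle in $V/\Gamma$ consisting of $b$ distinct parallel subtori for each $P\in\mathcal P$, oriented by $P$. Define $A'$ likewise from $\mathcal Q$. Then there are integral polyhedral chains $Z,Y$ in the product torus with*
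$$A\times A'=Z+\partial Y,\qquad\mathbf M(Z)<\mathbf M(A\times A').$$

*Proof.* Identify the integral homology of the product torus with $\Lambda_*(\Gamma\oplus\Gamma')$. A subtorus in direction $P$ has class $a_PP$, where $a_P$ is its volume. By (2), the integral class $\omega=\sum a_Pa_QP\wedge Q$ is a sum of simple vectors of total length less than $\sum a_Pa_Q$.

Approximate these by rational simple vectors, and expand the small rational error in a lattice basis. We may thus assume that every summand is a rational multiple of the class of a subtorus. Choose $b$ to clear the denominators. Then $b^2\omega$ is represented by an integral sum $Z$ of subtori with
$$\mathbf M(Z)<b^2\sum a_Pa_Q=\mathbf M(A\times A').$$
Since $[A\times A']=b^2\omega$, the chain $Y$ exists. ∎

Pad the bad pair of Section 4, and exchange its families if necessary, to obtain dimensions $(p,q)$. Inequality (2) gives $\xi$ and $\eta$. Multiplying them by Lebesgue measure on unit cubes gives $S$ and $T$. This proves part (1).

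For part (2), add an unused coordinate to each space. Apply Lemma 5 with the subtori at distinct heights in that coordinate, so that they are disjoint. Their full lifts $\tilde A,\tilde A'$ are locally finite disjoint unions of affine planes, each union calibrated by a constant form.

Lift $A,A',Z,Y$ cell by cell to compact chains $A_0,A_0',Z_0,Y_0$. The chain
$$D=A_0\times A_0'-Z_0-\partial Y_0$$
projects to zero. After subdivision it is therefore a finite sum of differences between a cell and a lattice translate of that cell.

Let $d=\dim(V\oplus V')$, and sum translates over a box of $j^d$ lattice points. The translates of $D$ telescope to a chain of mass $O(j^{d-1})$. The translates of $A_0\times A_0'$ form a portion of $\tilde A\times\tilde A'$ of mass $j^d\,\mathbf M(A\times A')$. This portion has the same boundary as an integral chain of mass at most
$$j^d\,\mathbf M(Z)+O(j^{d-1}),$$
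which is smaller for large $j$.

Let $M,N$ be the intersections of $\tilde A,\tilde A'$ with generic balls so large that $M\times N$ contains this portion. Replacing the portion lowers the mass of $M\times N$.

For codimension three, apply the same argument to the Hodge duals of the bad pair of Section 4, without adding the unused coordinates. ∎

## 6. Proof of Theorem B

To build cones we need a bad pair consisting of coordinate planes, each a nondegenerate maximum of its calibration.

### 6.1. A complex calibration from a code

Let $p$ be large, $n=3p$ and $s=\lceil\sqrt n\,\rceil$. Index the coordinates of $\mathbb C^n$ by $\{1,\dots,p\}\times\mathbb Z_3$.

Choose a maximal linear code $\mathcal F\subset\mathbb Z_3^p$ of minimum distance at least $s$. By maximality, the Hamming balls of radius $s$ about its words cover $\mathbb Z_3^p$. Hence
$$|\mathcal F|\ge3^p(2p+1)^{-s}=3^{p-o(p)}.$$
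Identify $S\in\mathcal F$ with the set of coordinates $\{(r,S_r)\}$.

**Lemma 6.** *For large $p$ there are signs such that $\varphi(\xi)=\sum_{S\in\mathcal F}\varepsilon_S\xi_S$ has $\|\varphi\|_{\mathbb C}=1$. A complex unit simple vector attains this value only if it is a multiple of some $e_S$ with $S\in\mathcal F$.*

*Proof.* Let $\xi$ be a wedge of $p$ unit vectors, with some $\xi_S\ne0$. Normalize the three coordinate weights for each $r$ to have sum one, and let $\nu$ be the resulting product probability measure on $\mathbb Z_3^p$. The $p$ normalizing constants have sum $p$, so their product is at most 1. By (1), $|\xi_S|^2\le\nu(S)$.

Let $T$ maximize $\nu$ on $\mathcal F$, and let $X,Y$ be independent samples from $\nu$. Then
$$\nu(\mathcal F\setminus\{T\})^2\le\sum_{S\in\mathcal F}\nu(S)\big(\nu(\mathcal F)-\nu(S)\big)=\Pr(X,Y\in\mathcal F,\ X\ne Y)\le2^{1-s}.$$
For the last inequality, condition on the unordered pairs $\{X_r,Y_r\}$. Then $X$ is uniform on a binary cube of some dimension $d$. The event requires $d\ge s$. The cube then contains at most $2^{d-s+1}$ codewords, since any $d-s+1$ of its coordinates determine a codeword.

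Thus $\sum_{S\ne T}|\xi_S|^2\le2^{(1-s)/2}$. For random signs, Hoeffding's inequality shows that
$$|\varphi(\xi)|\le\max_{S\in\mathcal F}|\xi_S|+0.01\tag{5}$$
fails with probability at most $4\exp(-c2^{s/2})$.

Take a $1/(100p)$-net of the unit sphere with $\exp(O(p\log p))$ points. It gives $\exp(O(p^2\log p))$ tuples, so some signs satisfy (5) on all of them. Replacing a unit tuple by a nearest net tuple changes the value of any form $\psi$ by at most $\|\psi\|_{\mathbb C}/100$. Consequently $\|\varphi\|_{\mathbb C}\le2$, and (5) holds for all unit tuples with $0.04$ in place of $0.01$.

Suppose now that $\xi$ is unit and simple with $|\varphi(\xi)|\ge1$. Then $|\xi_S|\ge0.96$ for some $S\in\mathcal F$. So $\xi$ spans the graph of a map $L:\mathbb C^S\to\mathbb C^{S^c}$ with
$$1+|L|^2\le\det(I+L^*L)=|\xi_S|^{-2},$$
which gives $|L|\le0.3$.

Write $\varphi\big(\bigwedge_{j\in S}(e_j+Le_j)\big)=\varepsilon_S+F(L)$. The polynomial $F$ vanishes to order at least $s$ at zero, by the distance of the code. On $|L|\le1$ it is bounded by $1+2\sqrt{\mathrm e}<5$. The Schwarz lemma gives $|F(L)|\le5|L|^s$. For $s\ge5$ and $0<|L|\le0.3$ we obtain
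$$|\varphi(\xi)|\le\frac{1+5|L|^s}{\sqrt{1+|L|^2}}<1.$$
Hence $L=0$. ∎

### 6.2. A nondegenerate bad pair

**Lemma 7.** *There is a bad pair $(\mathcal P,\mathcal Q)$ of oriented coordinate planes, and a form $\varphi_0$ equal to 1 on $\mathcal P$, such that for some $c>0$ and all planes $\xi$,*
$$\varphi_0(\xi)\le1-c\operatorname{dist}(\xi,\mathcal P)^2.\tag{6}$$
*The family $\mathcal Q$ has such a form too. Each ambient space has a coordinate unused by its family.*

*Proof.* Assign the $n$ complex coordinates to distinct cells of an $s\times s$ array. Let $\mathcal G$ be the group of isometries of $\mathbb C^n$ generated by conjugating all coordinates in one row, or all coordinates in one column. With $\varphi$ from Lemma 6, let $\varphi_0$ be the average of $g^*\hat\varphi$ over $g\in\mathcal G$. Then $\|\varphi_0\|\le1$.

Define twists using signed coordinate bases. The twists of $\varepsilon_Se_S$ are then oriented coordinate planes, obtained by replacing $e_j$ with $Je_j$ for $j$ in an even subset $K\subset S$. All even subsets occur equally often. The form $\hat\varphi$ is the sum of the monomials dual to these planes.

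Averaging over $\mathcal G$ retains exactly those planes for which $K$ meets every row and column evenly. For each $S$, these make up a fraction at least $4^{-s}$ of the twists. Let $\mathcal P$ be the family of retained planes. Any two of them differ in at least four basis vectors. For different $S$ this follows from the code distance. For equal $S$, a nonempty set meeting every row and column evenly has at least four cells.

We claim that $\varphi_0$ calibrates no other plane. Suppose $\varphi_0(\xi)=1$. Then $\hat\varphi(g\xi)=1$ for all $g$. By Lemma 6, $\xi$ lies in some $\mathbb C^S$. By equality in Hadamard's inequality, a real orthonormal basis of $g\xi$ is Hermitian orthonormal. So the Kähler form vanishes on $g\xi$.

Let $\omega_{ab}$ be the area form of the coordinate in cell $(a,b)$. We have shown that $\sum\sigma_a\tau_b\omega_{ab}$ vanishes on $\xi$ for all $\sigma,\tau\in\{\pm1\}^s$. Thus every $\omega_{ab}$ vanishes on $\xi$. The projection of $\xi$ to each complex axis then has rank at most one, so
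$$\xi=\varepsilon_S\bigwedge_{(a,b)\in S}\mathrm e^{i\theta_{ab}}e_{ab}$$
as a real wedge product.

The equations $\hat\varphi(g\xi)=1$ now say that $\sum\sigma_a\tau_b\theta_{ab}\in2\pi\mathbb Z$. Taking the difference in $\sigma_a$ and then in $\tau_b$ gives $4\theta_{ab}\in2\pi\mathbb Z$. So $\xi$ is a coordinate plane, and hence $\xi\in\mathcal P$.

Add an unused coordinate. This creates no new calibrated planes. In graph coordinates $L$ about any $P\in\mathcal P$,
$$\varphi_0=\frac{1+O(|L|^4)}{\sqrt{\det(I+L^{\mathsf T}L)}}.$$
Compactness now gives (6). The same construction with $*\varphi$ gives $\mathcal Q$.

Suppose $\Phi$ calibrates all the products. Discard the unused coordinates and average $\Phi$ over $\mathcal G\times\mathcal G$. It still equals 1 on products of retained twists, and it vanishes on all other products of twists. Therefore $B_\Phi(e_S,e_S)\ge16^{-s}$ for each $S\in\mathcal F$. Proposition 1 gives
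$$3^{p-o(p)}\le4(3\mathrm e)^{p/2}.$$
This is false for large $p$, because $\mathrm e<3$. ∎

### 6.3. From subtori to minimizing cones

Fix the $p$-form $\varphi_0$ on $\mathbb R^N$ given by Lemma 7. For an integer $k$, put
$$\mathbb T=\mathbb R^{k+N}\big/\{\pi z:z\in\mathbb Z^{k+N},\ \textstyle\sum z_a\text{ even}\},\qquad X(\theta)=\bigotimes_{a=1}^{k+N}(\cos\theta_a,\sin\theta_a).$$
Since $\langle X(\theta),X(\theta')\rangle=\prod\cos(\theta_a-\theta'_a)$, the map $X$ embeds $\mathbb T$ isometrically in a unit sphere. Put $\ell=k+p+1$, and consider the closed $(\ell-1)$-form
$$\Omega=d\theta_1\wedge\dots\wedge d\theta_k\wedge\varphi_0(d\theta_{k+1},\dots,d\theta_{k+N}).$$

**Lemma 8.** *For all large $k$, the cone over $X(A)$ is mass-minimizing for every finite disjoint union $A$ of subtori calibrated by $\Omega$.*

*Proof.* Constants here may depend on $\varphi_0$, but not on $k$.

*Step 1: tubular coordinates.* The mixed derivatives $\partial_KX(\theta)$, for subsets $K$ of the indices, form an orthonormal basis of the ambient space. Let $\mathcal N_\theta$ be the span of those with $|K|\ge2$.

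Put $\lambda=\langle X(\theta),X(\theta')\rangle$. The squared length of the projection of $X(\theta')$ to $\mathcal N_\theta$ is the probability that at least two events occur among independent events of probabilities $\sin^2(\theta_a-\theta_a')$. Conditioning on the first event that occurs bounds this by $(1-\lambda^2)^2$. So for $w\in\mathcal N_\theta$ with $|w|<1/2$ and for $\theta'\ne\theta$,
$$\langle X(\theta)+w,X(\theta')\rangle\le\lambda+2|w|(1-\lambda)<1.$$
Thus a point $y=r(X(\theta)+w)$ with $r>0$ determines $\theta$ as the unique maximizer of $\langle y,X(\cdot)\rangle$. It then determines $r$ and $w$.

Put $h_{ab}=\langle w,\partial_a\partial_bX\rangle$ and $\varrho=r|w|$. The symmetric matrix $h$ has zero diagonal, and $|h|\le\sqrt2|w|$. Differentiation gives
$$dr=\langle X,dy\rangle,\qquad d\varrho=\langle w/|w|,dy\rangle,\qquad r\big((I-h)d\theta\big)_a=\langle\partial_aX,dy\rangle,$$
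with the middle formula for $w\ne0$. The right-hand sides are orthonormal covectors. Since $I-h$ is invertible, $(r,\theta,w)$ are smooth tubular coordinates.

*Step 2: for $|w|\le1/4$,*
$$\|r^{\ell-1}\Omega\|\le\exp(C|w|^2).\tag{7}$$
The covectors $\alpha_a=r\,d\theta_a$ have Gram matrix $(I-h)^{-2}=I+2h+H$, where $H$ is positive semidefinite and $\operatorname{tr}H\le C|w|^2$. Since $h$ has zero diagonal, $\prod_{a\le k}|\alpha_a|\le\exp(C|w|^2)$.

In $r^{\ell-1}\Omega$ we may project the last $N$ covectors orthogonally to the first $k$. Their new Gram matrix is a Schur complement, equal to $I+2h'+O(|w|^2)$, where $h'$ is the last $N\times N$ block of $h$. It remains to bound the comass of the pullback of $\varphi_0$ by the square root of this matrix, which is $I+h'+O(|w|^2)$.

On a plane $\xi$, that pullback equals
$$\varphi_0(\xi)+\varphi_0(h'\cdot\xi)+O(|w|^2),$$
where $h'$ acts as a derivation. At $P\in\mathcal P$ the middle term equals the trace of $h'$ on $P$, because $P$ is a critical point of $\varphi_0$. This trace is zero, since $P$ is a coordinate plane. With $\Delta=\operatorname{dist}(\xi,\mathcal P)$, (6) therefore bounds the pullback by
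$$1-c\Delta^2+C|w|\Delta+C|w|^2\le1+C'|w|^2.$$
This proves (7).

*Step 3: the calibration.* Put $t=\ell^2|w|^2/16$ and
$$\eta=\ell^{-1}r^\ell(1-t)_+^2\,\Omega.$$
For $\ell>16$, extend $\eta$ by zero to the whole space. Its coefficients are homogeneous of degree one and $C^1$ away from the origin, so it is Lipschitz. For $t\le1$,
$$d\eta=(1-t)\Big[(1-t+4t/\ell)\,dr-\sqrt t\,d\varrho\Big]\wedge r^{\ell-1}\Omega.$$
The bracket has length at most $1+4t/\ell$, because $(1-t)^2+t\le1$. By (7), for large $\ell$,
$$\|d\eta\|\le\exp\big(-t+4t/\ell+16Ct/\ell^2\big)\le1.$$

On the cone over $X(A)$, the form $d\eta=dr\wedge r^{\ell-1}\Omega$ restricts to the volume form. Mollifying $\eta$ gives smooth exact forms of comass at most one that converge to $d\eta$ away from the origin. Stokes' theorem and dominated convergence now prove that the cone is mass-minimizing. ∎

### 6.4. The product cone

Apply Lemma 8 to both families of Lemma 7, choosing the two values of $k$ so that $\ell$ is the same. The padded families form a rational bad pair on tori $\mathbb T,\mathbb T'$. Lemma 5 gives $A\times A'=Z+\partial Y$. The unused coordinates let us take the subtori disjoint.

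Pull this equation back under multiplication by $j$ on $\mathbb T\times\mathbb T'$. We get $A_j\times A_j'=Z_j+\partial Y_j$, where $A_j,A'_j$ are again disjoint unions of calibrated subtori. By scaling,
$$\frac{\mathbf M(Z_j)}{\mathbf M(A_j\times A_j')}=\kappa<1,\qquad\frac{\mathbf M(Y_j)}{\mathbf M(A_j\times A_j')}=O(1/j),$$
with $\kappa$ independent of $j$. The cones $C_1,C_2$ over $X(A_j),X'(A_j')$ are mass-minimizing by Lemma 8.

Let $D=[1,1+\epsilon]^2$. On $D\times\mathbb T\times\mathbb T'$, the embedding
$$(r,r',\theta,\theta')\mapsto\big(rX(\theta),\,r'X'(\theta')\big)$$
stretches tangent vectors by factors between $1$ and $1+\epsilon$. With $D$ suitably oriented, it maps $D\times A_j\times A_j'$ to a portion of $C_1\times C_2$ of mass at least $\epsilon^2\,\mathbf M(A_j\times A_j')$.

The integral chain
$$D\times A_j\times A_j'-\partial(D\times Y_j)=D\times Z_j-\partial D\times Y_j$$
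has the same boundary as $D\times A_j\times A'_j$. The mass of its image, divided by the mass of that portion, is at most
$$(1+\epsilon)^{2\ell}\Big(\kappa+O\big(1/(\epsilon j)\big)\Big).$$
This is less than 1 if we first take $\epsilon$ small and then $j$ large. So $C_1\times C_2$ is not minimizing among integral currents.

Finally, place $C_1,C_2$ in orthogonal spaces and let $C=C_1\cup C_2$. By (1), $|\pi_1\xi|+|\pi_2\xi|\le1$ for every $\ell$-plane $\xi$. The sums of the mollified calibrations therefore have comass at most one, and $C$ is mass-minimizing. Its link is a disjoint union of embedded flat tori.

The cone $C\times C$ contains $C_1\times C_2$ as a portion, so it is not minimizing. By scaling, it fails in every neighbourhood of the origin. ∎

## 7. Proof of Theorem C

*Upper bound.* Write a plane in $V\oplus V'$ as $(a+b)\wedge\xi$, where $\xi$ is a plane, $a\in V$, $b\in V'$ and $|a|^2+|b|^2=1$. Contracting $\varphi\wedge\psi$ with $a+b$ bounds its value by $|a|K(p-1,q)+|b|K(p,q-1)$. Hence
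$$K(p,q)^2\le K(p-1,q)^2+K(p,q-1)^2.$$
Morgan's theorem [M, Theorem 5.1] gives $K(2,q)=K(p,2)=1$. Pascal's rule completes the induction.

*Lower bound.* Let $n=p+q$, and let $\varphi=\sum_{|I|=p}\varepsilon_I\,dx_I$ on $\mathbb R^n$ with random signs. Take a $1/(2p)$-net of the unit sphere with at most $(5p)^n$ points. The comass of $\varphi$ is at most twice its maximum modulus on net tuples. By Hoeffding's inequality and a union bound, some signs give $\|\varphi\|^2\le Cnp\log p$.

Evaluate $\varphi\wedge(*\varphi)'$ on the real simple vector $G(tI)$ from (3), with $t^2=p/q$. The value is $t^p\binom np$, and $|G(tI)|^2=(1+t^2)^n$. Therefore
$$K(p,q)\ge\frac{\big(b\binom np\big)^{1/2}}{Cnp\log p},\qquad b=\binom np\frac{t^{2p}}{(1+t^2)^n}.$$
Here $b$ is the probability of the mode $p$ of a binomial variable with mean $p$. By Markov's inequality the values $0,\dots,2p-1$ carry probability at least $1/2$, so $b\ge1/(4p)$. Finally, $\binom{n-4}{p-2}\le(p/n)^2\binom np$ and $\log p\le\sqrt p$. These give the stated bound. ∎
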